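# Kingman's bound for many servers, with renewal or overdispersed input

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Kingman-type bound on the mean queue length of the first-come-first-served n-server queue. It holds for every n and every load below one, needs only second moments, and has small explicit constants. It covers renewal input and positively associated input, including shot-noise Cox and Hawkes processes. The bound is Kingman's single-server expression plus a correction controlled by the Gini coefficient of the service time. The correction vanishes for service times with decreasing failure rate. It cannot be dropped in general: the multi-server Kingman inequality conjectured by Daley is false. We determine the true worst case up to an absolute constant. We then obtain the steady-state Halfin–Whitt limit for every service distribution of finite variance, with renewal or Poisson cluster input.

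## 1. Introduction

Koops, Boxma and Mandjes [16] analyse infinite-server queues with shot-noise Cox input. Their motivation is that real arrival streams are overdispersed, and that infinite-server systems are used to approximate finite-server ones. This paper treats the finite-server system itself. We ask how long its queue is, and how it is determined by the infinite-server system.

### 1.1 Previous results

Let Q be the steady-state number of waiting jobs and ρ the load. Let c_a and c_s be the coefficients of variation of the interarrival and service times. For one server, Kingman's bound [14] gives

$$\mathbb E Q\le \frac{c_a^2+c_s^2}{2(1-\rho)}.\tag{1}$$

Daley conjectured that (1) holds for the GI/GI/n queue for all n; see [5] and the history in [18, §1]. Two bounds of order 1/(1−ρ) that are uniform in n are known for broad classes of service laws.

* Li and Goldberg [18] obtained the first. It requires a service-time moment of order 2+δ. Its constant exceeds 10²¹ and diverges as δ↓0. They ask whether this divergence is necessary, and they list (1) as open.
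* Hong [11] obtained a constant proportional to sup_t E[S−t | S≥t]/ES, where S is the service time. This is small for many light-tailed laws. It is infinite unless S has an exponentially bounded tail.

Both results assume renewal input. For Hawkes input, Chen and Hong [4] prove moment bounds with one server. Many-server staffing under overdispersion has relied on infinite-server proxies, as in [10].

In the Halfin–Whitt regime, convergence of the steady state is known for exponential [8], deterministic [12] and finitely supported lattice [7] service times. Gamarnik and Goldberg [6] proved tightness under 2+δ moments and technical conditions. The most general convergence theorem is due to Aghajani and Ramanan [1]. It requires renewal input, a bounded continuously differentiable hazard rate, 3+δ service moments and further smoothness. Reed [20] proved the finite-horizon limit for general service times.

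### 1.2 Model

There are n servers working first come, first served. Service times are i.i.d. copies of S>0, independent of the arrivals. We choose the time unit so that ES=1, and assume σ²=Var S=c_s²<∞. Write F for the law and the distribution function of S, and F̄=1−F.

Let X(t) be the number of jobs in the system. The numbers of waiting jobs, busy servers and idle servers are

$$Q=(X-n)^+,\qquad B=X\wedge n,\qquad I=n-B.$$

Let Y(t) be the number of jobs in the infinite-server system with the same arrivals and service times.

For a stationary arrival process A of rate λ, put ρ=λ/n. The *steady state* is the limit of the system started empty in the remote past (§2). A process written without a time argument denotes its steady-state value at time 0.

A point process A is *associated* if Cov(f(A),f′(A))≥0 for all bounded measurable f, f′ that do not decrease when points are added.

Two constants of the service law appear below. The first is the Gini coefficient

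$$g=\mathbb E(S-S')^+\le \min\{1,\sigma/\sqrt2\},$$

where S′ is an independent copy of S. For the second, take a renewal process 0=T₀<T₁<⋯ with spacings of law F. Let L_x be the length of the interval [T_m,T_{m+1}) that contains x, and set

$$h(v)=\sup_{x\ge0}\mathbb P(L_x>v),\qquad \varepsilon=\int_0^\infty\big(h(v)-\mathbb E[S;S>v]\big)\,dv .$$

### 1.3 New results

**Theorem 1.** *Let n≥1 and ρ<1.*

*(a) For renewal input with c_a<∞,*
$$\mathbb EQ\le\frac{c_a^2+\rho(\sigma^2+2\varepsilon)}{2(1-\rho)}.$$

*(b) For stationary associated input with liminf_{T→∞} Var A(0,T]/(λT) ≤ d,*
$$\mathbb EQ\le\frac{\rho\,(d+\sigma^2+2\varepsilon)}{2(1-\rho)}.$$

*(c) Always 0≤ε≤g(1+σ²). If S is deterministic or has decreasing failure rate, then ε=0.*

So second moments suffice, which answers the question of Li and Goldberg. Finite service variance is necessary already for n=1.

The conjectured inequality (1) holds for every n when the failure rate is decreasing. This includes all finite-variance mixtures of exponentials, such as hyperexponential and Lomax laws, and Weibull and gamma laws with shape at most one. For every M/GI/n queue, (1) holds up to the factor 1+2g≤3.

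Part (b) applies to every Poisson cluster process whose cluster size |C| has a finite second moment, with d=E|C|²/E|C| (Lemma 6). In particular:

* for the shot-noise Cox process of [16], with shot size J and decay rate r, we may take d=1+EJ²/(r EJ);
* for a linear Hawkes process with branching ratio m<1, we may take d=(1−m)⁻².

**Theorem 2.** *(a) Inequality (1) is false for every n≥13. It remains false if its right side is multiplied by any constant independent of n.*

*(b) Let 𝒦(a,s) be the supremum of (1−ρ)EQ over all GI/GI/n queues with c_a=a and c_s=s, where n≥1 and ρ<1 are arbitrary. Then*
$$\tfrac1{22}\,(a^2+s+s^2)\le \mathcal K(a,s)\le\tfrac32\,(a^2+s+s^2).$$

The conjecture therefore misses a term linear in c_s, and up to constants it misses nothing else.

Next consider systems with n servers and arrival rates λ_n such that (n−λ_n)/√n→β>0. The law F is fixed, and the input is of one of two types.

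* **(R)** Stationary renewal, with interarrival times distributed as τ/λ_n, where Eτ=1 and d=Var τ<∞.
* **(C)** Poisson cluster, with a fixed cluster law, d=E|C|²/E|C|<∞, and cluster rate λ_n/E|C|. This is the scaling used in [16].

In both cases (Y_n−λ_n)/√n converges to a centred stationary Gaussian process Z, whose covariance is given in Lemma 9.

**Theorem 3.** *Let F have finite variance, and assume (R) or (C). The finite-dimensional distributions of the steady-state process (X_n−n)/√n converge to those of x̂, the unique integrable process that is jointly stationary with Z and satisfies*
$$\hat x(t)=Z(t)-\beta+\int \hat x(t-s)^+\,F(ds).\tag{2}$$
*Moreover, E x̂(0)⁺ ≤ (d+σ²+2ε)/(2β). Except in the D/D/n case, both P(X_n≥n) and the fraction of jobs that wait converge to P(x̂(0)>0)∈(0,1).*

Equation (2) is the stationary form of Reed's equation [20]. Theorem 3 needs no density, smoothness or non-lattice condition. It concerns only the number in system, whereas [1] also treats a function-valued state.

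The link with the infinite-server system also holds at finite n.

**Proposition 4.** *For any stationary input with EQ<∞,*
$$X(t)=Y(t)+\int Q(t-s)\,F(ds)+M(t),\qquad \mathbb EM(t)=0,\quad \mathbb EM(t)^2\le\mathbb EQ .$$

By Theorem 1, the error M is of order n^{1/4} in the Halfin–Whitt regime, while the fluctuations of X are of order n^{1/2}.

**Method.** The classical obstacle is a covariance between idleness and residual work [15, 18]. The main bounds of [11, 18] pass to a dominating system whose servers never idle. We work with the original system.

Since QI=0, we have EQ·EI=Cov(Q,B). We write Q as the arrival count, minus a renewal convolution of B, plus noise. The convolution gives a quadratic form with a favourable sign. The noise is controlled by varying one service time at a time, a step similar in spirit to Hong's removal of one server.

## 2. Preliminaries

**Monotonicity.** Number the jobs in order of arrival, breaking ties independently of the service times. Job j arrives at a_j, starts at k_j and leaves at k_j+S_j. As in [13],

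$$k_j=\max\big\{a_j,\ \text{the $n$-th largest of }(k_i+S_i)_{i<j}\big\},\tag{3}$$

with k_j=a_j if the job has fewer than n predecessors. Also,

$$Q(t)=\sum_j\mathbf 1\{a_j\le t<k_j\},\qquad B(t)=\sum_j\mathbf 1\{k_j\le t<k_j+S_j\}.\tag{4}$$

By induction in (3), k_j depends only on the arrival times and on (S_i)_{i<j}. It is continuous and nondecreasing in each service time, and it does not decrease when a job is inserted. Hence X(t), Q(t) and B(t) do not decrease when a job is inserted or lengthened. Since k_j≥a_j, we have X≥Y.

**Steady state.** For stationary input, keep only the arrivals after time −T and let T→∞. The start times increase, and their limits define stationary processes X and Q. When EQ<∞, Campbell's formula shows that all limiting start times are finite, and (4) continues to hold.

Let Q⁰, B⁰, I⁰ refer to the system started empty at time 0. By monotonicity and stationarity, EQ⁰(t) and EB⁰(t) are nondecreasing. Also ∫₀ᵀEB⁰(t)dt≤λT. Therefore

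$$\mathbb EQ^0(t)\uparrow\mathbb EQ\in[0,\infty],\qquad \mathbb EI^0(t)\ge n-\lambda.\tag{5}$$

**Renewal facts.** Let U(x)=Σ_{m≥0}P(T_m≤x), which vanishes for x<0. We also write U for the corresponding measure. For a measure π, put (π∗f)(t)=∫f(t−s)π(ds). For x∈ℝ and s≥0,

$$U(x)=\mathbf 1\{x\ge0\}+\mathbb EU(x-S),\qquad U([x-s,x])\le U(s),\qquad s\le U(s)\le s+\mathbb ES^2.\tag{6}$$

The last inequality is Lorden's [19]. The others are standard [2, Ch. V].

**Lemma 5.** *If f is bounded and integrable on ℝ, and ∫|f|(U∗|f|)<∞, then*
$$\int f\,(U*f)\ \ge\ \frac12\Big(\int f\Big)^2+\frac12\int f^2 .$$

*Proof.* Let Π be the stationary renewal process with spacings F, which has intensity one. Put W=Σ_{x∈Π}f(x). Campbell's formula gives EW=∫f and

$$\mathbb E\sum_{x,y\in\Pi,\ x\le y}f(x)f(y)=\int f\,(U*f).$$

Thus 2∫f(U∗f)=EW²+∫f², and EW²≥(EW)². ∎

**Lemma 6.** *A stationary Poisson cluster process is associated, and Var A(0,T] ≤ λT·E|C|²/E|C|.*

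*Proof.* The process is an increasing function of the Poisson process of pairs (centre, cluster). Poisson processes are associated by the Harris–FKG inequality [17, Thm 20.4].

Let ν=λ/E|C| be the cluster rate, and let C(·) be the counting measure of a cluster centred at 0. Then

$$\operatorname{Var}A(0,T]=\nu\,\mathbb E\int C(-x,T-x]^2\,dx\le\nu\,\mathbb E\Big[|C|\int C(-x,T-x]\,dx\Big]=\nu T\,\mathbb E|C|^2.\qquad∎$$

For shot-noise input, a shot J generates a Poisson(J/r) number of arrivals. For Hawkes input, |C| is the total progeny of a Poisson(m) branching process [9]. This gives the values of d stated in §1.3.

## 3. A finite-horizon inequality

The central estimate assumes neither stationarity nor any dependence structure for the arrivals.

**Theorem 7.** *Feed an initially empty system with any point process on [0,∞) whose total count N satisfies EN²<∞. Let A(t) be the number of arrivals by time t. Then*

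$$\int_0^\infty\Big\{\mathbb EQ(t)\,\mathbb EI(t)+\tfrac12\operatorname{Var}B(t)+\operatorname{Cov}\big(N-A(t),B(t)\big)\Big\}dt\le\tfrac12\operatorname{Var}N+\big(\tfrac12\sigma^2+\varepsilon\big)\mathbb EN.\tag{7}$$

*Proof.* **Step 1: a pathwise identity.** Define

$$\eta(x,s)=U(x)-U(x-s)-\mathbf 1\{x\ge0\}.$$

By (6), Eη(x,S)=0 for every x. By (4),

$$(U*B)(t)=\sum_{j\le N}\big[U(t-k_j)-U(t-k_j-S_j)\big].$$

The number of jobs started by time t is A(t)−Q(t). Hence

$$Q(t)=A(t)-(U*B)(t)+\sum_{j\le N}\eta(t-k_j,S_j).\tag{8}$$

Every job is eventually served, so

$$\int_0^\infty B(t)\,dt=\sum_{j\le N}S_j.\tag{9}$$

Put Ξ=Σ_{j≤N}(1+U(S_j)). By (6), EΞ²<∞. Each of A(t), (U∗B)(t), Σ_j|η(t−k_j,S_j)| and ∫B is at most Ξ. These bounds justify all the uses of Fubini's theorem below.

Since Q(t)I(t)=0, we have Cov(Q(t),B(t))=EQ(t)EI(t). We take the covariance of each term of (8) with B(t) and integrate over t.

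**Step 2: the arrival term.** By (9), ∫Cov(N,B(t))dt=Var N. Thus

$$\int\operatorname{Cov}(A(t),B(t))\,dt=\operatorname{Var}N-\int\operatorname{Cov}(N-A(t),B(t))\,dt.\tag{10}$$

**Step 3: the convolution term.** Apply Lemma 5 to each path of f=B−EB, extended by zero to t<0. By (9), E(∫f)²=Var N+σ²EN. Taking expectations gives

$$\int\operatorname{Cov}\big((U*B)(t),B(t)\big)\,dt\ge\tfrac12\big(\operatorname{Var}N+\sigma^2\mathbb EN\big)+\tfrac12\int\operatorname{Var}B(t)\,dt.\tag{11}$$

**Step 4: the noise term.** Fix j. Condition on the arrivals, with j≤N, and on all service times except S_j. Write E_j for this conditional expectation. The start time k_j is now fixed, so E_jη(t−k_j,S_j)=0.

Let B_s(t) be the value of B(t) when S_j=s. All departure times are continuous and nondecreasing in s. Hence s↦B_s(t) is bounded, nondecreasing and left-continuous. So there is a finite measure μ_t on (0,∞) with

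$$B_s(t)=B_{0+}(t)+\mu_t((0,s)).$$

By (9), ∫μ_t([s′,s))dt=s−s′ whenever 0<s′<s. In other words,

$$\int_0^\infty\mu_t(\cdot)\,dt\quad\text{is Lebesgue measure on }(0,\infty).\tag{12}$$

For x≥0,

$$\mathbb E[U(x)-U(x-S);S>v]=\sum_{m\ge0}\mathbb P(T_m\le x<T_{m+1},\ T_{m+1}-T_m>v)=\mathbb P(L_x>v).$$

Therefore

$$\mathbb E[\eta(x,S);S>v]=\mathbb P(L_x>v)-\bar F(v)\le h(v)-\bar F(v).\tag{13}$$

For x<0 the left side of (13) is zero. The upper bound still holds, because h(v)≥P(L₀>v)=F̄(v). With x=t−k_j we obtain

$$\mathbb E_j[\eta(x,S_j)B(t)]=\int\mathbb E[\eta(x,S);S>v]\,\mu_t(dv)\le\int(h-\bar F)\,d\mu_t .$$

Now integrate over t and use (12). Since ∫E[S;S>v]dv=1+σ² and ∫F̄=1, the right side integrates to σ²+ε. Summing over j gives

$$\int\operatorname{Cov}\Big(\sum_{j\le N}\eta(t-k_j,S_j),\,B(t)\Big)dt\le(\sigma^2+\varepsilon)\,\mathbb EN.\tag{14}$$

Combining (8), (10), (11) and (14) proves (7). ∎

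## 4. Proof of Theorem 1

### Part (c)

By the renewal-reward theorem, the time average of P(L_x>v) converges to E[S;S>v]. Hence h(v)≥E[S;S>v] and ε≥0.

By (6), η(x,s)=EU(x−S′)−U(x−s). So (13) gives, for x≥0,

$$\mathbb P(L_x>v)-\bar F(v)=\mathbb E\big[U(x-S')-U(x-S);\ S>v\big].$$

The contribution of the event {S>v, S′>v} vanishes by symmetry. By (6), the rest is at most E[U(S−S′); S′≤v<S]. Take the supremum over x, integrate over v and apply Lorden's inequality:

$$\sigma^2+\varepsilon\le\mathbb E\big[(S-S')^+\,U(S-S')\big]\le\mathbb E\big[((S-S')^+)^2\big]+g\,\mathbb ES^2=\sigma^2+g(1+\sigma^2).$$

This is the upper bound on ε. It gives ε=0 for deterministic S.

Suppose F has decreasing failure rate. By a theorem of Brown [3], U is then concave on [0,∞). Since U(x)/x→1, the measure U dominates Lebesgue measure on [0,∞).

Let α_x be the age of the renewal process at time x. For 0≤y≤x,

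$$\mathbb P(\alpha_x\le y)=\int_{[x-y,x]}\bar F(x-z)\,U(dz)\ge\int_0^y\bar F(a)\,da .$$

For y>x this lower bound is trivial. So α_x is stochastically smaller than the law with density F̄.

Given α_x=a, the probability that L_x>v is F̄(v∨a)/F̄(a), which is nondecreasing in a. Hence

$$\mathbb P(L_x>v)\le\int_0^\infty\bar F(v\vee a)\,da=\mathbb E[S;S>v],$$

and ε=0.

### Part (b)

Apply Theorem 7 to the arrivals in (0,T]. For t>T the integrand in (7) is nonnegative, because N−A(t)=0. So, for any stationary input with finite second moments,

$$\int_0^T\Big\{\mathbb EQ^0(t)\,\mathbb EI^0(t)+\tfrac12\operatorname{Var}I^0(t)+\operatorname{Cov}\big(A(t,T],B^0(t)\big)\Big\}dt\le\tfrac12\operatorname{Var}A(0,T]+\lambda T\big(\tfrac12\sigma^2+\varepsilon\big).\tag{15}$$

Both A(t,T] and E[B⁰(t) | A] are nondecreasing functions of A. For associated input the covariance in (15) is therefore nonnegative. (Truncate A(t,T] and pass to the limit.) By (5),

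$$\frac{n-\lambda}{T}\int_0^T\mathbb EQ^0(t)\,dt\le\frac{\operatorname{Var}A(0,T]}{2T}+\lambda\big(\tfrac12\sigma^2+\varepsilon\big).$$

Let T→∞ along a sequence attaining the liminf. This proves (b).

### Part (a)

Let τ denote an interarrival time, and let R_t be the time from t to the first arrival after t. The variable λR_t has density P(λτ>·)≤1 and mean (1+c_a²)/2. We also use the standard limit Var A(0,T]/T→λc_a².

Multiply (15) by θ²e^{−θT} and integrate over T>0. For the covariance term, note that

$$\int_t^\infty\theta^2e^{-\theta T}A(t,T]\,dT=\theta e^{-\theta t}\sum_{a_j>t}e^{-\theta(a_j-t)}.$$

Condition on R_t and on the history of the system up to time t. The last sum then has mean e^{−θR_t}/(1−Ee^{−θτ}). Its covariance with B⁰(t) is therefore Cov(V_{θ,t},I⁰(t)), where

$$V_{\theta,t}=\frac{1-e^{-\theta R_t}}{1-\mathbb Ee^{-\theta\tau}} .$$

As θ↓0, V_{θ,t}→λR_t in L¹ by dominated convergence. The convergence is uniform in t by stationarity. Since I⁰≤n, we get

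$$\limsup_{\theta\downarrow0}\int_0^\infty\theta e^{-\theta t}\Big\{\mathbb EQ^0(t)\,\mathbb EI^0(t)+\tfrac12\operatorname{Var}I^0(t)+\operatorname{Cov}(\lambda R_t,I^0(t))\Big\}dt\le\tfrac\lambda2(c_a^2+\sigma^2+2\varepsilon).\tag{16}$$

Fix t and put p_k=P(I⁰(t)≥k) for k≥1. Nested events are positively correlated, so

$$\operatorname{Var}I^0(t)\ge\sum_kp_k(1-p_k).$$

A nonnegative variable with density at most one has expectation at least p²/2 on any event of probability p. Hence

$$\mathbb E[\lambda R_t\,I^0(t)]\ge\tfrac12\sum_kp_k^2.$$

Since Σp_k=EI⁰(t), these two bounds give

$$\tfrac12\operatorname{Var}I^0(t)+\operatorname{Cov}(\lambda R_t,I^0(t))\ge-\tfrac12c_a^2\,\mathbb EI^0(t).$$

So the expression in braces in (16) is at least (EQ⁰(t)−c_a²/2)·EI⁰(t).

If EQ≤c_a²/2, there is nothing to prove. Otherwise (5) and (16) give

$$(n-\lambda)\big(\mathbb EQ-\tfrac12c_a^2\big)\le\tfrac\lambda2(c_a^2+\sigma^2+2\varepsilon),$$

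which rearranges to (a). ∎

## 5. From infinitely many servers to n servers

All processes below are taken jointly measurable, and identities hold almost surely for each t. The symbol ⇒ denotes convergence of finite-dimensional distributions.

### 5.1 Proof of Proposition 4

We have X(t)−Y(t)=Σ_jD_j, where

$$D_j=\mathbf 1\{t-k_j<S_j\le t-a_j\}.$$

Let p_j be the conditional expectation of D_j given A and (S_i)_{i<j}. These data determine k_j, so

$$p_j=\int\mathbf 1\{a_j\le t-s<k_j\}\,F(ds),\qquad\sum_jp_j=(F*Q)(t).$$

The martingale differences D_j−p_j are orthogonal, and E(D_j−p_j)²≤Ep_j. Hence M(t)=Σ_j(D_j−p_j) has mean zero and second moment at most E(F∗Q)(t)=EQ. ∎

### 5.2 The infinite-server limit

**Lemma 8.** *Let π be a probability measure. Suppose (V_n,G_n)⇒(V,G), where G_n(t,s) is a random field with sup_n∫E G_n(t,s)² π(ds)<∞ for each t. Then*
$$\Big(V_n,\int G_n(\cdot,s)\,\pi(ds)\Big)\Rightarrow\Big(V,\int G(\cdot,s)\,\pi(ds)\Big).$$

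*Proof.* Replace π by the empirical measure of p independent samples from π. For fixed p, convergence follows by conditioning on the samples. The replacement causes an L² error of O(p^{−1/2}) uniformly in n, and the same holds for G by Fatou's lemma. Let p→∞. ∎

The next lemma is standard in substance. We include a proof to show that it needs no regularity of F.

**Lemma 9.** *Under (R) or (C), Var A_n(0,t]≤(1+2d)λ_n t for all t>0. The processes y_n=(Y_n−λ_n)/√n have bounded second moments, and y_n⇒Z. Here Z is a centred stationary Gaussian process whose covariance Γ is continuous, nonnegative and vanishes at infinity. Under (R),*
$$\Gamma(t)=\int_0^\infty\big(F(u)+d\,\bar F(u)\big)\bar F(u+|t|)\,du .$$
*Under (C),*
$$\Gamma(t)=\frac1{\mathbb E|C|}\,\mathbb E\int\psi(u)\,\psi(u+t)\,du,$$
*where ψ(u) is the infinite-server occupancy at time u produced by one cluster centred at 0.*

*Proof.* Under (C), the variance bound is Lemma 6. Since ψ≤|C| and ∫ψ is the total work of the cluster, E∫ψ²≤E|C|². This gives the stated properties of Γ. Any vector (Y_n(t_i))_i is distributed as a fixed square-integrable Lévy process evaluated at time λ_n. Its covariances are λ_nΓ(t_i−t_l), and the central limit theorem applies.

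Under (R), let U_A be the renewal function of the interarrival times. By Lorden's inequality,

$$\operatorname{Var}A_n(0,t]=\lambda_n\int_0^t\big(2U_A(s)-2\lambda_ns-1\big)\,ds\le(1+2d)\lambda_nt.$$

Split Y_n(t) into E[Y_n(t) | A_n]=∫A_n(t−s,t]F(ds) and a remainder. By the renewal central limit theorem and Lemma 8, the first part, centred and scaled, converges to a Gaussian process with covariance d∫F̄(u)F̄(u+|t|)du.

Given A_n, the remainder is a sum of independent, centred, bounded terms. Its conditional covariance at times t₀ and t₀+t, for t≥0, is

$$\sum_{a_j\le t_0}F(t_0-a_j)\,\bar F(t_0-a_j+t).$$

For any integrable φ, n⁻¹Σ_jφ(a_j)→∫φ in L¹. This holds for step functions by the variance bound, and in general by approximation. The conditional Lindeberg theorem now gives an independent Gaussian limit with covariance ∫F(u)F̄(u+|t|)du. The same estimates bound the second moments, and the properties of Γ follow from its formula. ∎

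For the shot-noise input of [16], conditioning on the intensity gives

$$\Gamma(t)=\int_{|t|}^\infty\bar F(u)\,du+\frac{\mathbb EJ^2}{2\,\mathbb EJ}\int_0^\infty\!\!\int_0^\infty\bar F(u)\bar F(v)\,e^{-r|t+u-v|}\,du\,dv .$$

### 5.3 Forgetting the remote past

For a process ζ, define the iterates

$$x_1=\zeta,\qquad x_{m+1}=\zeta+F*x_m^+.\tag{17}$$

Let P_K=K⁻¹Σ_{k=0}^{K−1}F^{∗k}, which is a probability measure. The next lemma takes the place of the Markov-process ergodic theory used in earlier work.

**Lemma 10.** *Let (ζ,x) be jointly stationary, with Eζ=−β<0, Eζ²<∞ and Ex⁺≤c<∞. Suppose x=ζ+F∗x⁺. Then x_m≤x_{m+1}≤x, and for all m,K≥1,*

$$\mathbb E\big[(x-x_m)\wedge1\big]\le\frac cm+\frac1\beta\Big(\mathbb E|P_K*\zeta+\beta|+\frac cK+K\|\zeta\|_2\sqrt{2c/m}\Big).$$

*Proof.* The monotonicity follows by induction. Write q=x⁺, i=x⁻, q_m=x_m⁺, i_m=x_m⁻ and q₀=0. Since x≥ζ, we have ‖i‖₂≤‖ζ‖₂.

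Taking expectations in the two equations gives Ei=β and

$$\delta_m:=\mathbb E(q_m-q_{m-1})=\mathbb E(i_m-i).$$

The second expression is nonincreasing in m, and the first sums to at most c. Hence δ_m≤c/m.

Put Δ=q−q_m≥0 and f=Δ∧1. Since x−x_m=Δ+(i_m−i), it remains to bound Ef. Subtracting the two equations gives

$$\Delta-F*\Delta=i-i_m+F*(q_m-q_{m-1})\le F*(q_m-q_{m-1}).$$

Thus E[f·(Δ−F∗Δ)]≤δ_m.

Let φ(u)=u∧1 and Φ(u)=∫₀ᵘφ. Because 0≤φ′≤1, for all u,w≥0 we have

$$\Phi(w)-\Phi(u)\ge\varphi(u)(w-u)+\tfrac12\big(\varphi(w)-\varphi(u)\big)^2 .$$

Take u=Δ(0) and w=Δ(−S), with S independent of everything else. The left side has mean zero by stationarity. Hence E(f(0)−f(−S))²≤2δ_m. For an independent renewal sequence (T_k), the triangle inequality gives

$$\|f(0)-f(-T_k)\|_2\le k\sqrt{2\delta_m}.$$

Now fi=0, because Δ≤q. Therefore

$$\mathbb E[f(0)\,i(-T_k)]=\mathbb E\big[(f(0)-f(-T_k))\,i(-T_k)\big]\le k\sqrt{2\delta_m}\,\|\zeta\|_2.\tag{18}$$

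Finally, convolve the identity −ζ=i−q+F∗q with P_K. The terms in q telescope, giving

$$\beta=(P_K*\zeta+\beta)+P_K*i+\frac{F^{*K}*q-q}{K}.$$

Multiply by f, take expectations, and use (18) and 0≤f≤1. This yields

$$\beta\,\mathbb Ef\le\mathbb E|P_K*\zeta+\beta|+K\sqrt{2\delta_m}\,\|\zeta\|_2+c/K.\qquad∎$$

### 5.4 Proof of Theorem 3

Put

$$x^n=\frac{X_n-n}{\sqrt n},\qquad\zeta^n=\frac{Y_n+M_n-n}{\sqrt n},\qquad c=\frac{d+\sigma^2+2\varepsilon}{2\beta}.$$

Theorem 1 gives limsup E(xⁿ)⁺≤c. Proposition 4 gives xⁿ=ζⁿ+F∗(xⁿ)⁺ and E(M_n/√n)²→0. By Lemma 9, ζⁿ⇒Z−β, with bounded second moments and Eζⁿ→−β.

Let x_mⁿ and x_m be the iterates (17) for ζⁿ and Z−β respectively. We have ‖x_mⁿ‖₂≤m‖ζⁿ‖₂. So Lemma 8 and induction give x_mⁿ⇒x_m for each m.

**Existence.** Since x_mⁿ≤xⁿ, Fatou's lemma gives Ex_m⁺≤c. The increasing limit x̂=lim x_m is therefore integrable, with Ex̂⁺≤c. It satisfies (2) by monotone convergence.

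**Convergence and uniqueness.** Let (T_k) and (T′_l) be independent renewal sequences with spacings F. By (6), for any b>0,

$$\mathbb E(P_K*Z)^2=\frac1{K^2}\sum_{k,l<K}\mathbb E\,\Gamma(T_k-T_l')\le\frac{\Gamma(0)\,U(2b)}K+\sup_{|t|>b}\Gamma(t).$$

Thus E|P_K∗Z|→0 as K→∞. For fixed K, Lemma 8 and the second-moment bound give

$$\mathbb E|P_K*\zeta^n-\mathbb E\zeta^n|\to\mathbb E|P_K*Z|.$$

Apply Lemma 10 to (ζⁿ,xⁿ). Let n→∞, then m→∞, then K→∞. We get

$$\lim_{m\to\infty}\limsup_{n\to\infty}\mathbb E\big[(x^n-x^n_m)\wedge1\big]=0 .$$

Together with x_mⁿ⇒x_m and x_m↑x̂, this proves xⁿ⇒x̂.

Lemma 10 also applies to any integrable solution of (2) that is jointly stationary with Z. It shows that this solution equals lim x_m, which proves uniqueness.

**No atoms.** Outside the D/D/n case, Γ(0)>0. Realise Z as

$$Z(t)=Z^\perp(t)+\xi\,\Gamma(t)/\Gamma(0),$$

where ξ=Z(0) is independent of Z^⊥. Fix Z^⊥. Since Γ≥0, every x_m is nondecreasing in ξ, and so is x̂. By (2), x̂(0) is strictly increasing in ξ wherever it is finite. Hence x̂(0) has no atoms, and

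$$\mathbb P(X_n\ge n)\to\alpha:=\mathbb P(\hat x(0)>0).$$

We have α>0 because x̂≥Z−β, and α<1 because Ex̂⁻=β.

**The fraction of jobs that wait.** By stationarity, for any δ>0 this fraction is

$$w_n=(\lambda_n\delta)^{-1}\,\mathbb E\,\#\{j:\ 0<a_j\le\delta,\ k_j>a_j\}.$$

Take δ=n^{−3/4}. Let H_n count the arrivals and departures in (0,δ], so that EH_n=2λ_nδ=o(√n).

If X_n(0)−n>H_n, every arrival in (0,δ] waits. If X_n(0)−n<−H_n, none does. The probabilities of these two events tend to α and 1−α. By Lemma 9, A_n(0,δ]/(λ_nδ)→1 in L². Hence liminf w_n≥α and liminf(1−w_n)≥1−α. ∎

## 6. Proof of Theorem 2

**(a)** Both sides of (1) are unchanged by a change of time unit, so we drop the normalisation ES=1 here. Let arrivals occur at unit spacing, and let

$$S=\begin{cases}n+1&\text{with probability }1/4,\\ n-1&\text{with probability }3/4.\end{cases}$$

Then c_a=0, ES=n−½, Var S=¾ and 1−ρ=1/(2n). The right side of (1) equals 3n/(2n−1)².

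At any time, the past arrivals have ages u, u+1, u+2, … for some u∈[0,1). In the infinite-server system, the youngest n−1 are present. The next two are each present independently with probability ¼, and all the others have left. Thus Y=n−1+Binomial(2,¼). Since X≥Y,

$$\mathbb EQ\ge\mathbb E(Y-n)^+=\tfrac1{16}.$$

But 3n/(2n−1)² is less than 1/16 for n≥13, and it tends to zero as n→∞.

**(b)** Theorem 1 and g≤min{1,s/√2} give

$$\mathcal K(a,s)\le\tfrac12(a^2+s^2)+g(1+s^2)\le\tfrac12a^2+\tfrac32s^2+\tfrac s{\sqrt2}.$$

For the lower bound, first take n=1 and let ρ↑1. By Kingman's heavy-traffic theorem [2, §X.7], (1−ρ) times the waiting time converges in law to an exponential variable with mean (a²+s²)/2. Little's law and Fatou's lemma give

$$\mathcal K(a,s)\ge\tfrac12(a^2+s^2).\tag{19}$$

Next take input (R) with d=a² and any nondegenerate F. Then Γ(0)≥∫FF̄=g. Choose β=0.6√Γ(0), and let G be a standard normal variable. By X_n≥Y_n and Lemma 9,

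$$\liminf_n\,(1-\rho_n)\,\mathbb EQ_n\ge\beta\,\mathbb E(Z(0)-\beta)^+=0.6\,\Gamma(0)\,\mathbb E(G-0.6)^+\ge\frac g{10},$$

since E(G−0.6)⁺>0.168. So, with deterministic arrivals, a term of order g is unavoidable for every service law.

For 0<s<1, take S=1±s with equal probabilities. Then g=s/2, so 𝒦(a,s)≥s/20. For s≥1 the same bound follows from (19), and for s=0 it is trivial. Hence a²+s²+s≤22𝒦(a,s). ∎

## 7. What remains open

The counterexamples use arrivals that are more regular than Poisson. For Poisson input we have proved (1) when ε=0, and within a factor 1+2g≤3 in general. We have not settled whether (1) holds exactly for every M/GI/n queue.
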